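\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.5cm]{geometry}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemme}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bpsi}{\bar\psi}
\newcommand{\bom}{\bar\omega}
\newcommand{\old}{\mathrm{old}}

\title{Forced 2D Euler flows in domains with a corner: non-uniqueness for every obtuse or reentrant angle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that Yudovich's uniqueness theorem for the forced Euler equations fails in every bounded simply connected planar domain having a corner of angle $\theta\in(\pi/2,2\pi)$, $\theta\neq\pi$. Two different solutions start from rest under the same force. Their vorticities and the curl of the force are H\"older continuous up to the boundary and arbitrarily small. In particular the theorem fails in some convex domains, and the only polygons in which it holds are the rectangles and the triangles without an obtuse angle. We first describe by a conformal map the singular motion along the walls near the corner, then use this motion to amplify a perturbation through infinitely many scales.
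\end{abstract}

\section{Introduction}

We consider an inviscid incompressible fluid filling an open, bounded and simply connected set $\Omega\subset\R^2$, under the action of a force $f$. Its velocity $u$ and its pressure $p$ satisfy
\[
\partial_tu+u\cdot\nabla u=-\nabla p+f,\qquad \nabla\cdot u=0,\qquad u\cdot n=0\ \text{ on }\partial\Omega .
\]
Set $\omega=\operatorname{curl}u$ and $g=\operatorname{curl}f$. The velocity is recovered from the vorticity through the Green's function $G_\Omega$:
\[
u=\nabla^\perp\Delta^{-1}\omega,\qquad \Delta^{-1}\omega(w)=\int_\Omega G_\Omega(w,w')\,\omega(w')\,\dd w'.
\]
With the notation $\{\varphi,\psi\}=\nabla^\perp\varphi\cdot\nabla\psi$, the system becomes
\begin{equation}\label{euler}
\partial_t\omega+\{\Delta^{-1}\omega,\omega\}=g .
\end{equation}
Every bounded $g$ comes from a force, namely $f=\nabla^\perp\Delta^{-1}g$. Given bounded functions $\omega_0$ and $g$, a \emph{Yudovich solution} is a bounded distributional solution of \eqref{euler} with initial value $\omega_0$. We say that \emph{Yudovich's theorem holds in $\Omega$} if, for all such data and on every finite time interval, there is at most one Yudovich solution.

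This is the case in smooth domains \cite{Yu}. Existence of solutions was extended to convex domains in \cite{Ta,BDT} and to very general domains in \cite{GL}, and it is natural to ask whether uniqueness extends as well. It was obtained for corners of angle $\pi/m$, $m\geq2$, in \cite{BDT}, and for all angles up to $\pi/2$ in \cite{LMW,DT}. It was also obtained in \cite{AN2} for a class of domains without corners, which contains the convex $C^{1,\alpha}$ domains. For larger angles, the available results assume that the vorticity is constant near the singular part of the boundary \cite{La,LZ,HZ}, or that it is non-negative and supported on one side of the bisector \cite{AN1}. The case of angles larger than $\pi/2$ is stated as an open problem in \cite{AN1,AN2}. Non-uniqueness is known in the plane for \emph{unbounded} vorticity, with a force \cite{Vi} and, in recent preprints, without one \cite{Ch,Co,HQSZ}.

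We say that $\Omega$ has a \emph{corner of angle $\theta$} if, after a rigid motion, it coincides near the origin with the sector $\Sigma=\{0<\arg w<\theta\}$. The positive result for corners reads as follows.

\begin{theo}[Di Plinio and Temam \cite{DT}]\label{known}
Assume that $\partial\Omega$ is $C^{1,1}$ except at finitely many corners, all of angle at most $\pi/2$. Then $\|\Delta^{-1}\omega\|_{W^{2,q}}\leq Cq\|\omega\|_{L^q}$ for $2\leq q<\infty$. Consequently Yudovich's theorem holds in $\Omega$.
\end{theo}

The force plays no role in this statement, since it cancels in the equation for the difference of two solutions. Our aim is to show that the restriction on the angles cannot be weakened.

\begin{theo}\label{main}
Let $\Omega$ be open, bounded and simply connected, with a corner of angle $\theta\in(\pi/2,2\pi)\setminus\{\pi\}$. There exists $\beta>0$ with the following property. There are functions $g,\omega^+,\omega^-\in C^\beta([0,\infty)\times\overline\Omega)$, of arbitrarily small norm and smooth in $(0,\infty)\times\Omega$, such that $\omega^+$ and $\omega^-$ both solve \eqref{euler}, and
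\[
\omega^+(0)=\omega^-(0)=0,\qquad \omega^+(t)\neq\omega^-(t)\quad\text{for every }t>0 .
\]
\end{theo}

A polygon whose angles are all at most $\pi/2$ has at most four vertices. Theorems \ref{known} and \ref{main} therefore give a complete classification.

\begin{coro}
Yudovich's theorem holds in a simple polygon if and only if this polygon is a rectangle or a triangle without an obtuse angle.
\end{coro}

We know of no earlier example of non-uniqueness with bounded vorticity in a convex domain. We stress that our example uses the force, which is allowed in \cite{Yu,BDT,DT}. The works \cite{AN1,AN2} consider $g=0$, and our argument does not decide that case.

Theorem \ref{main} reduces to a linear statement, by an observation of Golovkin \cite{Go}, used for the Euler equations in \cite{DoM}. Let $\bom=\Delta\bpsi$ be any background flow, with $\bpsi=0$ on $\partial\Omega$. Suppose that $\eta$ solves the linearized equation
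\begin{equation}\label{lin}
\partial_t\eta+\{\bpsi,\eta\}+\{\Delta^{-1}\eta,\bom\}=0 .
\end{equation}
Then $\omega^\pm=\bom\pm\eta$ both solve \eqref{euler} with
\begin{equation}\label{force}
g=\partial_t\bom+\{\bpsi,\bom\}+\{\Delta^{-1}\eta,\eta\}.
\end{equation}
We thus need a non-zero solution of \eqref{lin} with $\eta(0)=0$, for which $\bom$, $\eta$ and $g$ are H\"older continuous.

Part of our argument resembles the one by which Donati \cite{Do}, extending \cite{MP}, shows that point vortices almost never hit the boundary. After a conformal change of variables, the singular part of the velocity is seen to be tangent to the level lines of a function built from $G_\Omega$. Combined with the conservation of area, this gives bounds that are uniform along a regularized dynamics. We work with the flow of constant vorticity, which is tangent to the level lines of its stream function and whose velocity gradient blows up at the corner. Tangency and conservation of area keep our perturbations under control (Lemmas \ref{flow} and \ref{area}). They put no limit on the deformation \emph{along} the level lines, and we show that it is very large over very short times. The coordinates in which we measure it are an adaptation of those of \cite{AN2}.

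The background then acts as follows. A weak wave imprints the current perturbation on a small square near the corner. The square is stretched, which multiplies the velocity of the imprint by a large factor $\mu$. A second weak wave converts the imprint into a shear. Undoing the stretching multiplies the velocity of this shear by $\mu$ again, and the result is felt by the next, larger square. Growth by unmixing is the Orr mechanism \cite{Orr}, and its combination with a weak wave is related to the echoes studied in \cite{DeM}. A cascade coming from infinitely small scales also appears, for the Navier--Stokes equations, in \cite{CP}.

In Section \ref{secgeo} we study the flow near the corner. In Section \ref{secamp} we define the background and prove that it amplifies perturbations. Section \ref{secend} contains the construction of an approximate dynamics and the end of the proof of Theorem \ref{main}.

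\section{The flow near the corner}\label{secgeo}

{\small List of notations:
\begin{itemize}
\item points of $\Omega$ are complex numbers $w$, and $\Omega$ coincides with $\Sigma$ for $|w|<R$;
\item $\kappa=\pi/\theta\in(1/2,2)$ and $\gamma=2/\kappa-2\in(-1,2)\setminus\{0\}$;
\item $\|\zeta\|_{-1}=\|\nabla\Delta^{-1}\zeta\|_{L^2}$, which is the supremum of $\int\zeta\varphi$ over $\varphi\in H^1_0$ with $\|\nabla\varphi\|_{L^2}\leq1$;
\item $\Psi=\Delta^{-1}1$ and $U=\nabla^\perp\Psi$, and $\Phi_s$ is the flow of $U$, which preserves area;
\item $C,C_j$ are constants that may change from line to line; $a\lesssim b$ means $a\leq Cb$, and $a\asymp b$ means $a\lesssim b\lesssim a$;
\item working \emph{in units $r$} means replacing $\Omega$ by $\Omega/r$, a vorticity $\omega$ by $\omega(r\,\cdot)$ and a stream function $\psi$ by $r^{-2}\psi(r\,\cdot)$. This leaves \eqref{lin} unchanged.
\end{itemize}}

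\subsection{The conformal map}

The map $z=x+iy=w^\kappa$ sends $\Sigma$ onto the upper half-plane. The area element is $\rho\,\dd x\,\dd y$ with $\rho=\kappa^{-2}|z|^\gamma$, and
\[
\Delta=\rho^{-1}\Delta_z,\qquad \nabla\varphi\cdot\nabla\psi=\rho^{-1}\nabla_z\varphi\cdot\nabla_z\psi,\qquad \{\varphi,\psi\}=\rho^{-1}(\varphi_x\psi_y-\varphi_y\psi_x).
\]

\begin{lemme}\label{torsion}
There exist $A>0$ and $\sigma>0$ such that, for small $z\neq0$ with $y\geq0$ and for every $j\geq0$,
\[
|\nabla_z^j(\Psi+Ay)|\leq C_j|z|^{1+\sigma-j}.
\]
\end{lemme}
\begin{proof}
The odd extension of $\Psi$ in $y$ solves $\Delta_z\Psi=\operatorname{sign}(y)\rho$ near $0$. As $\gamma>-1$, the right-hand side is in $L^q$ for some $q>2$. Hence $\Psi\in C^{1,\sigma}$ with $\sigma=1-2/q<1+\gamma$. Since $\Psi$ is negative and subharmonic in $\Omega$, Hopf's lemma gives $\nabla_z\Psi(0)=(0,-A)$ with $A>0$. This proves the case $j=0$. The other cases follow from rescaled boundary Schauder estimates on dyadic half-annuli.
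\end{proof}

\subsection{Green's function}

The Green's function of $\Omega/r$ is $G_r(w',w)=G_\Omega(rw',rw)$. That of $\Sigma$ is
\[
G_\Sigma(w',w)=\frac1{2\pi}\log\left|\frac{z'-z}{z'-\bar z}\right| .
\]

\begin{lemme}\label{green}
As $r\to0$, $G_r-G_\Sigma\to0$ in $C^\infty_{\rm loc}(\Sigma\times\Sigma)$.
\end{lemme}
\begin{proof}
Near the corner, $G_\Omega-G_\Sigma$ is harmonic in each variable and vanishes when $w$ is on a side of $\Sigma$. It is bounded for $|w'|\leq R/4$ and $|w|=R/2$. By the maximum principle and odd reflection in $z$, it is $O(|z|)$ uniformly for $|w'|\leq R/4$. As $G_\Sigma$ is invariant under dilations, $G_r-G_\Sigma$ tends to $0$ locally uniformly. The derivatives converge by harmonicity.
\end{proof}

\subsection{Intermediate lemmas}

The first lemma uses that $U$ is tangent to the level lines of $\Psi$.

\begin{lemme}\label{flow}
There exists $s_*>0$ such that, for $w\in\Omega$ close enough to the corner, $\Phi_s(w)$ is defined for $0\leq s\leq s_*$. Let $d=|\Psi(w)|$. The trajectory stays at distance $\gtrsim d^2$ from $\partial\Omega$. The derivatives of order $j$ in $(s,w)$ of the flow at $w$, and of the inverse flow at $\Phi_s(w)$, are bounded by $C_jd^{-C_j}$.
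\end{lemme}
\begin{proof}
By Lemma \ref{torsion}, in a small half-disc of the $z$-plane we have $-\Psi_y\asymp1$, hence $|\Psi|\asymp y$. Since $\Psi$ is constant along the trajectory, $y\asymp d$ on it. Moreover $\dot x=-\Psi_y/\rho\asymp|z|^{-\gamma}$. Thus $x$ increases, and a trajectory starting close to $0$ needs a time bounded from below to leave the half-disc. Its distance to $\partial\Omega$ is $\gtrsim y|z|^{1/\kappa-1}\gtrsim d^2$.

Lemma \ref{torsion} also gives $|\nabla^jU|\leq C_j|w|^{\kappa-1-j}$. In particular $|\nabla U|\lesssim|z|^{-1-\gamma}$, so along the trajectory
\[
\int|\nabla U|\,\dd s\lesssim\int_{-1}^1\frac{\dd x}{|x|+d}\lesssim\log\frac1d .
\]
By Gronwall's lemma, the linearized flow between any two times is bounded by $d^{-C}$. Higher derivatives are estimated inductively by Duhamel's formula.
\end{proof}

The next lemma describes the stretching. It is here that we use $\theta\neq\pi$.

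\begin{lemme}\label{stretch}
There exist $c_0\in(0,1)$, a point $w_0\in\Sigma$ and smooth coordinates $(Y,Z)$ near $w_0$, vanishing at $w_0$ and with $\{Y,Z\}=1$, such that the following holds on a small square $Q=\{|Y|,|Z|\leq\varrho_0\}$.
\begin{enumerate}
\item[(i)] The vector $\xi_0=\nabla^\perp Y(w_0)$, seen as a complex number, satisfies $(\xi_0/w_0)^3\in\R\setminus\{0\}$.
\item[(ii)] Let $r$ be small and $\mu=r^{-c_0}$. There exists $s\in(0,1/\mu]$ such that, with $F(w)=r^{-1}\Phi_s(rw)$, the functions $\widetilde Y=Y\circ F^{-1}$ and $\widetilde Z=Z\circ F^{-1}$ satisfy on $F(Q)$
\[
|\nabla\widetilde Y|^2=\mu^{-2}(1+\eps_1),\qquad \nabla\widetilde Y\cdot\nabla\widetilde Z=\eps_2,\qquad |\nabla\widetilde Z|^2=\mu^2(1+\eps_3).
\]
As functions of $(\widetilde Y,\widetilde Z)$, the $\eps_i$ tend to $0$ in $C^3$ when $r\to0$.
\end{enumerate}
\end{lemme}
\begin{proof}
\emph{The coordinates.} Set
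\[
T(x,y)=\int_0^x\rho(x',y)\,\dd x'+c\,y^{1+\gamma}.
\]
We take $c=0$ if $\gamma>0$. If $\gamma<0$, we choose $c$ so that
\[
T_y=-\kappa^{-2}\gamma y\int_x^\infty(x'^2+y^2)^{\gamma/2-1}\,\dd x' ,
\]
which is possible because the integral from $0$ to $\infty$ is a multiple of $y^{\gamma-1}$. Then $(T,y)$ are global coordinates on $\Sigma$ with $\{T,y\}=1$. The flow of the stream function $-y$ is the translation in $T$ at unit speed. With $b=T_y/\rho$ we have
\begin{equation}\label{metric}
|\nabla T|^2=\rho(1+b^2),\qquad \nabla T\cdot\nabla y=b,\qquad |\nabla y|^2=\rho^{-1}.
\end{equation}

If $\gamma<0$, we choose $w_0$ with $T(w_0)=0$ and set $Y=T$, $Z=y-y(w_0)$. Since $T$ is homogeneous, the ray through $w_0$ is a level line of $Y$. If $\gamma>0$, we choose $w_0^\kappa=e^{i\pi/3}$ and set $Y=y-y(w_0)$, $Z=T(w_0)-T$. The level line of $Y$ then makes an angle $\pi/3$ with the ray. In both cases (i) holds.

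\emph{The model flow.} Keep $y$ in a compact subset of $(0,\infty)$. Say that a function has order $q$ if its derivatives $\partial_x^i\partial_y^j$ are $O(x^{q-i})$ for $x\geq1$. Then $\rho^{-1}$ has order $-\gamma$, and $\partial_x\log\rho$ and $\partial_y\log\rho$ have order $-1$. If $\gamma<0$, then $T_y$ has order $\gamma-1$. If $\gamma>0$, it has order $q$ for every $q>\max(0,\gamma-1)$. In both cases $b$ has negative order.

The coordinate derivatives of the chart $(T,y)$ are $\rho^{-1}\partial_x$ and $\partial_y-b\,\partial_x$. As $1+\gamma>0$, they do not increase the order, and they map $\log\rho$ to functions of negative order. Therefore $b$, all its derivatives in this chart, and all derivatives of $\log\rho$ of positive degree tend to $0$ as $T\to+\infty$.

Translate $Q$ by $S$ in the variable $T$. Choose $S$ so that the value of $\rho$ at the image of $w_0$ is $\mu^{-2}$ if $\gamma<0$, and $\mu^2$ if $\gamma>0$. Then $S\to\infty$ and $S\lesssim\mu^C$. By \eqref{metric}, the relations in (ii) hold with this translation in place of $F$.

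\emph{The true flow.} In units $r$, the function $\Psi$ becomes $Ar^{\kappa-2}(-y+P_r)$, where $|\nabla_z^jP_r|\lesssim r^{\kappa\sigma}|z|^{1+\sigma-j}$ by Lemma \ref{torsion}. Set $s=Sr^{2-\kappa}/A$, so that $F$ is the flow of $-y+P_r$ at time $S$.

Consider, in the chart $(T,y)$, a fixed small neighborhood of the region swept by the translation. There $|z|\lesssim\mu^C$, the $C^6$ norm of $P_r$ is $\lesssim r^{\kappa\sigma}\mu^C$, and the $C^4$ norms of the coefficients \eqref{metric} are $\lesssim\mu^C$. The exponents $C$ do not depend on $c_0$. If $c_0$ is small enough, Gronwall's lemma shows that $F$ differs from the translation by $O(r^{\kappa\sigma}\mu^C)$ in $C^4(Q)$. This changes the $\eps_i$ by $O(r^{\kappa\sigma}\mu^C)$ in $C^3$. For $c_0$ small this error tends to $0$, and $s\leq1/\mu$.
\end{proof}

Note that $\partial_Z=\{Y,\cdot\}=\nabla^\perp Y\cdot\nabla$. Let $H(w')=\partial_Z^2G_\Sigma(w',w_0)$, where the derivatives act on the second variable. For $K>1$ we set $H_K(w)=K^{-2}H(Kw)$.

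\begin{lemme}\label{nondeg}
There exists $K>1$ such that $\partial_ZH_K(w_0)\neq0$.
\end{lemme}
\begin{proof}
Near $(w_0,w_0)$, $G_\Sigma(w',w)$ differs from $\frac1{2\pi}\operatorname{Re}\log(w'-w)$ by a smooth function. Hence, as $K\to1$,
\[
K\,\partial_ZH_K(w_0)=\xi_0\cdot\nabla H(Kw_0)=\frac{\operatorname{Re}\big((\xi_0/w_0)^3\big)}{\pi(K-1)^3}+O\big((K-1)^{-2}\big).
\]
We conclude by Lemma \ref{stretch} (i).
\end{proof}

We fix this $K$, and we shrink $Q$ so that the sets $K^jQ$, $j\in\mathbb Z$, are pairwise disjoint. The last lemma gives a bound that is not affected by area-preserving deformations.

\begin{lemme}\label{area}
Let $\eta\in L^2(\Omega/r)$ have a support of area at most $C$. Then $\|\eta\|_{-1}\lesssim r^{-c_0/20}\|\eta\|_{L^2}$.
\end{lemme}
\begin{proof}
The Sobolev embedding in $\Omega$ gives, after rescaling, $\|\varphi\|_{L^q}\leq C_qr^{-2/q}\|\nabla\varphi\|_{L^2}$ for $\varphi\in H^1_0(\Omega/r)$. Take $q=40/c_0$ and apply H\"older's inequality.
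\end{proof}

\section{Amplification by the background flow}\label{secamp}

\subsection{Construction of the background}

Let $k_0$ be a large integer. For $k\geq k_0$ we set $r_k=K^{-k}$ and $\lambda_k=r_k^{-c_0/20}$. Omitting the index $k$, we define
\[
\mu=\lambda^{20},\qquad \varrho=\tau=\lambda^{-1},\qquad \delta=\lambda^{-3},\qquad L=\lambda^2,\qquad \nu=L\mu^2 .
\]
Let $s_k$ and $F$ be given by Lemma \ref{stretch} with $r=r_k$. Let $Q_\varrho=\{|Y|,|Z|\leq\varrho\}$ and $B_k=r_kQ_{\varrho_k}$. The sets $B_k$ are pairwise disjoint.

Fix non-negative functions $\chi_0\in C_c^\infty((-1,1)^2)$ and $h_0\in C_c^\infty((0,1))$, both of integral $1$, and set
\[
\chi=\chi_0(Y/\varrho,Z/\varrho),\qquad \Theta=\nu Y+LZ .
\]
Let $t_k=4\sum_{j\geq k}\tau_j$. We divide $I_k=[t_{k+1},t_k]$ into four phases of length $\tau$. On a phase starting at time $t_*$ we put $h(t)=\delta\tau^{-1}h_0((t-t_*)/\tau)$, so that $\int h\,\dd t=\delta$. The background stream function is:
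\begin{itemize}
\item in phase 1, $\bpsi=h\,\nu^{-2}\chi\cos\Theta$, in units $r_k$;
\item in phase 2, $\bpsi=\delta^{-1}s_k\,h\,\Psi$, in the original units;
\item in phase 3, $\bpsi=h\,(L\mu)^{-2}(\chi\sin\Theta)\circ F^{-1}$, in units $r_k$;
\item in phase 4, $\bpsi=-\delta^{-1}s_k\,h\,\Psi$, in the original units.
\end{itemize}
We set $\bpsi=0$ for $t=0$ and for $t\geq t_{k_0}$, and $\bom=\Delta\bpsi$. Let $s(t)$ be the primitive of the coefficient of $\Psi$ with $s(0)=0$. It vanishes in phase 1 and at the times $t_k$, and it equals $s_k$ in phase 3.

In phases 2 and 4, $\bom$ is constant in space, so \eqref{lin} is the transport by $s'(t)U$. In phases 1 and 3, \eqref{lin} is a transport equation with a smooth, compactly supported field and a nonlocal term of lower order. It is uniquely solvable for smooth compactly supported data, and $\eta$ does not change outside the support of $\bpsi$.

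\subsection{Intermediate lemmas}

Until the end of this section we work in units $r_k$, and $o(1)$ refers to $k\to\infty$. In phase 3 we identify $F(Q)$ with $Q$ by means of $F$, and we write $(Y,Z)$ for $(\widetilde Y,\widetilde Z)$. The symbols $\nabla$, $\Delta$ and $\|\cdot\|_{-1}$ always refer to the physical space. We set
\[
(D_1,D_2,N)=(\partial_Y,\ \partial_Z,\ \nu)\ \text{ in phase 1},\qquad (D_1,D_2,N)=(\mu^{-1}\partial_Y,\ \mu\partial_Z,\ L\mu)\ \text{ in phase 3}.
\]
In both cases the $D_i$ are the derivatives of an area-preserving chart. Thus, summing over repeated indices,
\[
\{\varphi,\psi\}=D_1\varphi\,D_2\psi-D_2\varphi\,D_1\psi,\qquad \Delta=D_i(a^{ij}D_j).
\]
In phase 1, $(a^{ij})$ is a fixed smooth positive matrix, and we put $a_0=a^{11}(w_0)>0$. In phase 3, $a^{11}=1+\eps_1$, $a^{12}=\eps_2$ and $a^{22}=1+\eps_3$. In both phases $|D^ja|\lesssim N^j$ for $j\leq2$. Since $L\varrho\to\infty$, we have
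\begin{equation}\label{pump}
|D\bpsi|\lesssim h/N,\qquad |D^2\bpsi|+|\bom|\lesssim h,\qquad |D\bom|\lesssim hN .
\end{equation}

\begin{lemme}\label{stress}
Let $\varphi,\psi_1,\psi_2$ be smooth on $Q$, with $\varphi$ or $\psi_2$ compactly supported in its interior. Set $X=(-D_2\varphi,D_1\varphi)$. Then
\[
\mathcal B_\varphi(\psi_1,\psi_2):=\int\Delta\psi_1\{\psi_2,\varphi\}+\Delta\psi_2\{\psi_1,\varphi\}=\int M^{ij}D_i\psi_1D_j\psi_2,
\]
where $M^{ij}=a^{il}D_lX^j+a^{jl}D_lX^i-\{\varphi,a^{ij}\}$.
\end{lemme}
\begin{proof}
Since $\{\psi_2,\varphi\}=-X^lD_l\psi_2$, an integration by parts gives
\[
\int\Delta\psi_1\{\psi_2,\varphi\}=\int a^{ij}D_i\psi_1\big(D_jX^lD_l\psi_2+X^lD_lD_j\psi_2\big).
\]
Add the same identity with $\psi_1$ and $\psi_2$ exchanged. The terms with second derivatives combine into $a^{ij}X^lD_l(D_i\psi_1D_j\psi_2)$. Integrate this by parts, using $D_lX^l=0$.
\end{proof}

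\begin{lemme}\label{energy}
In phase 1 or 3, let $\xi$ be smooth, compactly supported, and such that $\partial_t\xi+\{\bpsi,\xi\}+\{\Delta^{-1}\xi,\bom\}=\mathcal R$. Then, throughout the phase,
\[
\|\xi(t)\|_{-1}\lesssim\|\xi(t_*)\|_{-1}+\int_{t_*}^t\|\mathcal R\|_{-1}\,\dd t' .
\]
\end{lemme}
\begin{proof}
Multiply the equation by $-\psi$, where $\psi=\Delta^{-1}\xi$. As $\int\psi\{\psi,\bom\}=0$, we get
\[
\frac12\frac{\dd}{\dd t}\|\xi\|_{-1}^2=\frac12\mathcal B_{\bpsi}(\psi,\psi)-\int\mathcal R\psi .
\]
By Lemma \ref{stress} and \eqref{pump}, $|\mathcal B_{\bpsi}(\psi,\psi)|\lesssim h\|\xi\|_{-1}^2$. We conclude by Gronwall's lemma.
\end{proof}

We shall estimate brackets by means of $\{\varphi,\psi\}=\nabla\cdot(\psi\nabla^\perp\varphi)$, which gives
\begin{equation}\label{bracket}
\|\{\varphi,\psi\}\|_{-1}\leq\|\psi\nabla\varphi\|_{L^2}.
\end{equation}

To compare the two phases, we define for $\zeta$ supported in $Q_\varrho$
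\[
\|\zeta\|_*=\sup\Big\{\int\zeta\varphi\ :\ \int_{Q_\varrho}\varphi=0,\ \ \|(\partial_Y\varphi,\partial_Z\varphi)\|_{L^2(Q_\varrho)}\leq1\Big\}.
\]
A \emph{wave} is a function $b_1\cos\Theta+b_2\sin\Theta$ with $b_1,b_2$ smooth and supported in $Q_\varrho$. Its \emph{size} is $\max_i\big(\|b_i\|_\infty+\varrho\|(\partial_Yb_i,\partial_Zb_i)\|_\infty\big)$. We write $\mathcal W$ for any wave of size $o(1)$.

\begin{lemme}\label{dual}
A wave of size $b$ satisfies $\|\cdot\|_*\lesssim b\varrho/\nu$. If $\zeta$ is supported in $Q_\varrho$ and $\int\zeta=0$, then $\|\zeta\|_{-1}\asymp\|\zeta\|_*$ in phase 1, and $\|\zeta\|_{-1}\lesssim\mu\|\zeta\|_*$ in phase 3.
\end{lemme}
\begin{proof}
For the first bound, integrate by parts once in $Y$ and use Poincar\'e's inequality $\|\varphi\|_{L^2(Q_\varrho)}\lesssim\varrho$.

To bound $\|\zeta\|_{-1}$ from above, restrict a test function of $H_0^1$ to $Q_\varrho$ and subtract its mean. We have $|(\partial_Y\varphi,\partial_Z\varphi)|\lesssim|\nabla\varphi|$ in phase 1, and $|(\partial_Y\varphi,\partial_Z\varphi)|\lesssim\mu|\nabla\varphi|$ in phase 3.

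For the lower bound in phase 1, a function of mean zero on $Q_\varrho$ extends to $H^1_0(Q_{2\varrho})$ with a comparable Dirichlet integral. The constant is independent of $\varrho$ by scaling.
\end{proof}

Direct differentiation, with $\varrho\to0$ and $L\varrho\to\infty$, gives
\begin{align}
\Delta(\chi\sin\Theta)&=-\nu^2(a_0\chi\sin\Theta+\mathcal W)&&\text{in phase 1},\label{lap1}\\
\Delta(\chi\sin\Theta)&=-2L^2\mu^2(\chi\sin\Theta+\mathcal W)&&\text{in phase 3}.\label{lap3}
\end{align}
For \eqref{lap3} we used $D_1\Theta=D_2\Theta=L\mu$ and $|D\chi|\lesssim\mu/\varrho=o(L\mu)$.

\subsection{One step of the cascade}

Let $C_0=2\|\nabla H_K\|_{C^1(Q)}/|\partial_ZH_K(w_0)|$. Consider a smooth function $\eta$ supported in a finite union of sets $B_j$ with $j>k$. In units $r_k$, let $\psi=\Delta^{-1}\eta$. We call $m=\partial_Z\psi(w_0)$ the \emph{signal} of $\eta$. We say that $\eta$ is \emph{admissible at level $k$} if $m\neq0$ and, in these units,
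\begin{equation}\label{adm}
\|\nabla\psi\|_{C^1(Q)}\leq C_0|m|,\qquad \|\eta\|_{L^2}\leq\lambda_k^9|m| .
\end{equation}

\begin{prop}\label{step}
Let $k$ be large, and let $\eta$ solve \eqref{lin} on $I_k$. Assume that $\eta(t_{k+1})$ is admissible at level $k$, with signal $m$. Then $\eta(t_k)$ is admissible at level $k-1$, and its signal $m'$ satisfies $|m'|\asymp\lambda_k^{30}|m|$. The constants are independent of $k$ and $\eta$.
\end{prop}
\begin{proof}
We write $\eta=\eta^\old+\zeta$, where $\eta^\old(t)$ is $\eta(t_{k+1})$ transported by $\Phi_{s(t)}$. The support of $\eta^\old(t)$ is disjoint from $\Phi_{s(t)}(B_k)$, and $\zeta(t)$ is supported in $\Phi_{s(t)}(B_k)$. By conservation of area, Lemma \ref{area} and \eqref{adm}, we have on all of $I_k$
\begin{equation}\label{oldbound}
\|\eta^\old(t)\|_{-1}\lesssim\lambda^{10}|m| .
\end{equation}
Set $\psi=\Delta^{-1}\eta$ and $\psi^\old=\Delta^{-1}\eta^\old$. In phases 1 and 3,
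\begin{equation}\label{zeta}
\partial_t\zeta+\{\bpsi,\zeta\}=-\{\psi,\bom\},\qquad \Delta\psi=\zeta\ \text{ on }Q .
\end{equation}
In phases 2 and 4, $\zeta$ is transported. In particular $\int\zeta=0$ at all times.

\medskip\noindent\emph{Step 1: the imprint.} In phase 1 we have $\partial_Y\bom=h\nu(a_0\chi\sin\Theta+\mathcal W)$, while $\partial_Z\bom$ is a wave of size $O(hL)$. By \eqref{adm}, $\partial_Z\psi^\old=m(1+O(\varrho))$ on $Q_\varrho$, and the first two derivatives of $\psi^\old$ are $O(|m|)$. Therefore
\[
-\{\psi^\old,\bom\}=mh\nu(a_0\chi\sin\Theta+\mathcal W).
\]
Let $\psi_1=-m\nu^{-1}\chi\sin\Theta$ and $E(t)=\int_{t_*}^th\leq\delta$. The function $\xi=\zeta-E\Delta\psi_1$ vanishes initially. It satisfies the equation of Lemma \ref{energy} with
\[
\mathcal R=-\big(\{\psi^\old,\bom\}+h\Delta\psi_1\big)-E\big(\{\bpsi,\Delta\psi_1\}+\{\psi_1,\bom\}\big).
\]
By \eqref{lap1}, the first parenthesis is a wave of size $o(|m|h\nu)$. It has integral zero, so by Lemma \ref{dual} its norm $\|\cdot\|_{-1}$ is $o(h\varrho|m|)$. By \eqref{pump} and \eqref{bracket}, the second parenthesis has norm $O(h\varrho|m|)$. Lemma \ref{energy} gives $\|\xi\|_{-1}=o(\delta\varrho|m|)$. Hence, throughout phase 1,
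\begin{equation}\label{phase1}
\|\zeta\|_*\lesssim\delta\varrho|m|,\qquad \|\nabla\psi\|_{L^2(Q_\varrho)}\lesssim\varrho|m|,
\end{equation}
and at its end
\begin{equation}\label{imprint}
\|\zeta-\delta m\nu a_0\chi\sin\Theta\|_*=o(\delta\varrho|m|).
\end{equation}

\medskip\noindent\emph{Step 2: the stretched imprint.} Phase 2 does not change $\zeta$ as a function of $(Y,Z)$. In phase 3, set
\[
\psi_3=-\frac{\delta ma_0}{2L}\,\chi\sin\Theta ,\qquad\text{so that}\quad \|\nabla\psi_3\|_{L^2}\lesssim\mu\delta\varrho|m|=\lambda^{16}|m| .
\]
By \eqref{lap3}, $\Delta\psi_3=\delta m\nu a_0(\chi\sin\Theta+\mathcal W)$. The function $\zeta-\Delta\psi_3$ has integral zero. By \eqref{imprint} and Lemma \ref{dual}, its norm $\|\cdot\|_{-1}$ is $o(\lambda^{16}|m|)$ at the beginning of phase 3. By \eqref{oldbound}, the same is true of $\xi=\eta-\Delta\psi_3$.

This function $\xi$ satisfies the equation of Lemma \ref{energy} with $\mathcal R=-\{\bpsi,\Delta\psi_3\}-\{\psi_3,\bom\}$. By \eqref{pump} and \eqref{bracket}, $\|\mathcal R\|_{-1}\lesssim h\lambda^{16}|m|$. Since $\int h\,\dd t=\delta\to0$, we obtain throughout phase 3
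\begin{equation}\label{phase3}
\|\nabla(\psi-\psi_3)\|_{L^2}=o(\lambda^{16}|m|).
\end{equation}

\medskip\noindent\emph{Step 3: the moments of $\zeta$.} Let $\varphi$ be a function of $(Y,Z)$ with $\|\varphi\|_{C^3(Q)}\leq1$. The integral $\int\zeta\varphi$, computed in these coordinates, is constant in phases 2 and 4. At the end of phase 1 it is $O(|m|)$, by \eqref{phase1}. In phase 3, relation \eqref{zeta} gives
\[
\frac{\dd}{\dd t}\int\zeta\varphi=\int\zeta\{\bpsi,\varphi\}+\bom\{\psi,\varphi\}=\mathcal B_\varphi(\psi,\bpsi).
\]
We compute the matrix $M$ of Lemma \ref{stress}. We have $D_2^2\varphi=\mu^2\partial_Z^2\varphi$, whereas $D_1D_2\varphi$, $D_1^2\varphi$ and $\{\varphi,a^{ij}\}$ are bounded. As $(a^{ij})=\mathrm{Id}+o(1)$, we find on $Q_\varrho$
\[
M^{12}=M^{21}=-\mu^2\partial_Z^2\varphi(w_0)+o(\mu^2),\qquad M^{11}=o(\mu^2),\qquad M^{22}=o(\mu^2).
\]
Moreover, for $i=1,2$,
\[
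D_i\psi_3=-\tfrac12\delta ma_0\mu\,(\chi\cos\Theta+o(1)),\qquad D_i\bpsi=\frac{h}{L\mu}\,(\chi\cos\Theta+o(1)).
\]
Finally $\int\chi^2\cos^2\Theta=(\frac12+o(1))\varrho^2\int\chi_0^2$. With $a_1=\frac12a_0\int\chi_0^2$, this yields
\[
\mathcal B_\varphi(\psi_3,\bpsi)=a_1mh\,\frac{\delta\mu^2\varrho^2}{L}\,\big(\partial_Z^2\varphi(w_0)+o(1)\big).
\]
By \eqref{phase3}, replacing $\psi_3$ by $\psi$ produces an error
\[
o\Big(\mu^2\cdot\mu\delta\varrho|m|\cdot\frac{h\varrho}{L\mu}\Big),
\]
which is absorbed in the $o(1)$. We integrate in time and use $\delta^2\mu^2\varrho^2/L=\lambda^{30}$. Uniformly in $\varphi$,
\begin{equation}\label{moment}
\int\zeta(t_k)\varphi=a_1\lambda^{30}m\,\big(\partial_Z^2\varphi(w_0)+o(1)\big).
\end{equation}

Relation \eqref{zeta} also gives $\frac{\dd}{\dd t}\|\zeta\|_{L^2}\leq\|\nabla\bom\|_\infty\|\nabla\psi\|_{L^2(Q_\varrho)}$. By \eqref{pump}, \eqref{phase1} and \eqref{phase3}, on $I_k$,
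\begin{equation}\label{L2}
\|\zeta\|_{L^2}\lesssim\delta\nu\varrho|m|+\delta L\mu\cdot\mu\delta\varrho|m|\lesssim\lambda^{38}|m| .
\end{equation}

\medskip\noindent\emph{Step 4: the new signal.} At time $t_k$ we have $s(t_k)=0$. The function $\psi^\old$ is harmonic in a fixed neighborhood of $KQ$, so \eqref{oldbound} gives $\|\nabla\psi^\old\|_{C^1(KQ)}\lesssim\lambda^{10}|m|$.

We apply \eqref{moment} to the first and second derivatives in $w'\in KQ$ of $G_{r_k}(w',\cdot)$. By Lemma \ref{green}, they converge in $C^3(Q)$ to those of $G_\Sigma(w',\cdot)$. Passing to units $r_{k-1}=Kr_k$, we obtain
\[
\nabla\psi(t_k)=a_1\lambda^{30}m\,\big(\nabla H_K+o(1)\big)\quad\text{in }C^1(Q).
\]
By Lemma \ref{nondeg}, $|m'|\asymp\lambda^{30}|m|$, and the first condition in \eqref{adm} holds by the choice of $C_0$. By \eqref{L2}, $\|\eta(t_k)\|_{L^2}\lesssim\lambda_k^8|m'|$. Since $\lambda_{k-1}\asymp\lambda_k$, the second condition holds for $k$ large.
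\end{proof}

\section{Completion of the proof of Theorem \ref{main}}\label{secend}

\subsection{Construction of an approximate dynamics}

Let $n>k_0$. We solve \eqref{lin} for $t\geq t_{n+1}$, starting from the function which equals $\partial_Z^2\chi$ in units $r_{n+1}$. This function is supported in $B_{n+1}$. In these units, and with $\lambda=\lambda_{n+1}$, its $L^2$ norm is $O(\lambda)$ and
\[
\int\partial_Z^2\chi\,\varphi=\lambda^{-2}\big(\partial_Z^2\varphi(w_0)+o(1)\big)\qquad\text{for }\|\varphi\|_{C^3(Q)}\leq1 .
\]
The argument of Step 4 above shows that it is admissible at level $n$.

By Proposition \ref{step}, the solution $\eta^n$ is admissible at level $k$ at time $t_{k+1}$, for $k_0\leq k\leq n$. Let $m_k^n$ be the corresponding signals. We multiply $\eta^n$ by a constant so that $m^n_{k_0}=1$. For $k_0$ large, Proposition \ref{step} gives
\begin{equation}\label{signals}
\prod_{j=k_0+1}^k\lambda_j^{-31}\leq|m_k^n|\leq\prod_{j=k_0+1}^k\lambda_j^{-1}=:\mathfrak m_k .
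\end{equation}
Since $\lambda_j$ grows geometrically, $\mathfrak m_k$ tends to $0$ faster than every power of $r_k$.

We return to the original units and write $\eta^n=\sum_{k=k_0}^{n+1}\zeta_k^n$, where $\zeta^n_k(t)$ is supported in $\Phi_{s(t)}(B_k)$. For $k\leq n$, the function $\zeta_k^n$ vanishes for $t\leq t_{k+1}$, and we extend it by zero to $[0,\infty)\times\R^2$. We claim the following uniform bound.

\begin{prop}\label{derivatives}
For every $j$ there exists $C_j$, independent of $k$ and $n$, such that
\[
\|\zeta_k^n\|_{C^j([0,\infty)\times\R^2)}\leq C_jr_k^{-C_j}\mathfrak m_k\qquad\text{for }k_0\leq k\leq n.
\]
On $[t_{n+1},\infty)\times\R^2$, the function $\zeta^n_{n+1}$ satisfies the same bound as $\zeta^n_n$.
\end{prop}

Its proof is given at the end of the section.

\subsection{End of the proof of Theorem \ref{main}}

By Proposition \ref{derivatives} and a diagonal extraction, each $\zeta_k^n$ converges to some $\zeta_k$ as $n\to\infty$, together with all its derivatives, locally uniformly in time. The limits satisfy the same bounds. Thus $\eta=\sum_{k\geq k_0}\zeta_k$ is smooth with bounded derivatives, and $\eta^n\to\eta$ in the same sense for $t>0$. We may pass to the limit in \eqref{lin}. Also $\eta(0)=0$, because $\zeta_k$ vanishes for $t\leq t_{k+1}$.

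By the lower bound in \eqref{signals}, $\eta(t_{k+1})\neq0$ for every $k$. At any later time, $\eta$ is the sum of $\eta(t_{k+1})\circ\Phi_{s(t)}^{-1}$ and of functions whose supports are disjoint from the support of this one. Hence $\eta(t)\neq0$ for every $t>0$.

We set $\omega^\pm=\bom\pm\eta$ and define $g$ by \eqref{force}. These functions are smooth in $(0,\infty)\times\Omega$ and satisfy \eqref{euler} there. It remains to estimate them.

Consider first $\bom$ and $\bar g=\partial_t\bom+\{\bpsi,\bom\}$ on $I_k$. In phases 1 and 3, relation \eqref{pump} gives
\[
|\bom|+|\bar g|\lesssim h+|h'|+h^2\lesssim\lambda_k^{-1},
\]
and this bound does not depend on the units. In phases 2 and 4, $\bom=s'(t)$ and $\bar g=s''(t)$ are $O(s_k\lambda_k^2)=O(\lambda_k^{-1})$.

In all phases, the first derivatives of $\bom$ and $\bar g$ in $(t,w)$ are $O(r_k^{-C})$; in phase 3 this follows from Lemma \ref{flow}. Both functions vanish near the endpoints of $I_k$. By interpolation, their $C^\beta$ norms on $I_k\times\overline\Omega$ are $O(\lambda_k^{\beta-1}r_k^{-C\beta})$. This is summable in $k$ if $\beta>0$ is small. So $\bom$ and $\bar g$ belong to $C^\beta([0,\infty)\times\overline\Omega)$, with norms tending to $0$ as $k_0\to\infty$.

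Consider next $\{\Delta^{-1}\eta,\eta\}=\sum_k\{\Delta^{-1}\eta,\zeta_k\}$. The functions $\Delta^{-1}\eta$ and $\Delta^{-1}\partial_t\eta$ are bounded, by the maximum principle. Since $|\Psi|\asymp r_k^\kappa$ on $B_k$, Lemma \ref{flow} shows that the support of $\zeta_k(t)$ stays at distance $\gtrsim r_k^{2\kappa}$ from $\partial\Omega$. On this support, interior estimates bound the first two space derivatives of these functions by $Cr_k^{-C}$. By Proposition \ref{derivatives}, the series converges in $C^1([0,\infty)\times\R^2)$.

Finally, \eqref{lin} is linear, so we may multiply $\eta$ by a small constant. This makes $\eta$ and $\{\Delta^{-1}\eta,\eta\}$ as small as we wish. Since $\omega^\pm$ are continuous and vanish at $t=0$, they are Yudovich solutions starting from rest. This proves Theorem \ref{main}.

\subsubsection*{Proof of Proposition \ref{derivatives}}

Write $\zeta=\zeta_k^n$, $\psi=\Delta^{-1}\eta^n$ and $r=r_k$. Consider first phases 1 and 3 of $I_k$, in the chart of the derivatives $D_i$. By Lemma \ref{flow}, the derivatives of any given order of this chart, of its inverse, of $a^{ij}$ and of $\bpsi$ are bounded by a power of $1/r$. In this chart, the distance from $Q_\varrho$ to $\partial Q$ is at least a power of $r$.

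We have $\Delta\psi=\zeta$ on $Q$. By \eqref{oldbound}, \eqref{phase1} and \eqref{phase3}, $\|\nabla\psi\|_{L^2}\lesssim\lambda^{16}\mathfrak m_k$. Interior elliptic estimates give, for $j\geq1$,
\[
\|D\psi\|_{H^j(Q_\varrho)}\leq C_jr^{-C_j}\big(\|\zeta\|_{H^{j-1}}+\mathfrak m_k\big).
\]
Differentiate \eqref{zeta} $j$ times. Apart from the transport term, the terms containing $j$ derivatives of $\zeta$ have coefficients $D^2\bpsi=O(h)$. Therefore
\[
\frac{\dd}{\dd t}\|\zeta\|_{H^j}\leq C_jh\,\|\zeta\|_{H^j}+C_jr^{-C_j}\big(\|\zeta\|_{H^{j-1}}+\mathfrak m_k\big).
\]
We have $\int h\,\dd t\leq1$, and the case $j=0$ is \eqref{L2}. An induction on $j$ bounds every Sobolev norm of $\zeta$ by a power of $1/r$ times $\mathfrak m_k$. Passing from the chart of phase 1 to that of phase 3 costs only a power of $\mu$. Time derivatives are obtained from \eqref{zeta}, using $\partial_t\psi=\Delta^{-1}\partial_t\zeta$.

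In phases 2 and 4, and for all $t\geq t_k$, the function $\zeta$ is transported by $\Phi_{s(t)}$. For $t\geq t_{k+1}$, each derivative of $s$ is bounded by a power of $1/r$, and $0\leq s(t)\leq s_*$. Since $|\Psi|\asymp r^\kappa$ on $B_k$, Lemma \ref{flow} gives the required bound.

The function $\zeta^n_{n+1}$ is only transported. The derivatives of its initial value are bounded by a power of $1/r_n$ times $|m_n^n|$, so the same argument applies. \qed

\end{document}
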